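\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\bd}{\boldsymbol\delta}
\newcommand{\M}{\mathsf M}
\newcommand{\N}{\mathsf N}
\newcommand{\Per}{\mathrm{Per}}

\title{Exponential decay for the loop $O(n)$ model at every edge weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that loop lengths in the loop $O(n)$ model on the hexagonal lattice have exponential tails for every real $n>4/\sqrt3\approx2.31$ and every edge weight $x>0$. The bound holds in every periodic Gibbs measure, with a rate that does not depend on $x$. In particular, the loop counterpart of Polyakov's prediction holds for all integers $n\ge3$. The predicted range is $n>2$, and the interval $2<n\le4/\sqrt3$ is not covered. We represent the loops as level lines of a height function on a half-line whose first edge is doubled, and we allow vortices on the lines of the doubled edge. We construct a state that is reflection positive in all three lattice directions, and show that transience of the height forces its vortices to bind in pairs. This bounds the free energy quadratically in the vortex fugacity, which is incompatible with long loops.
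\end{abstract}

\section{Introduction}

A loop configuration on the hexagonal lattice $\mathbb H$ is a spanning subgraph $\omega$ in which every degree is $0$ or $2$. Its nontrivial components are cycles, called loops, and bi-infinite paths. Let $D$ be a finite connected set of vertices with connected complement, and let $E(D)$ be the set of edges with both ends in $D$. For $n,x>0$ and a loop configuration $\xi$, the loop $O(n)$ measure is
\begin{equation}\label{eq:def}
\P^\xi_D(\omega)=\frac1{Z^\xi_D}\,x^{|\omega\cap E(D)|}\,n^{\#\{\text{loops of $\omega$ meeting }E(D)\}}
\end{equation}
on the loop configurations that agree with $\xi$ off $E(D)$. A Gibbs measure is a measure whose conditional laws are given by \eqref{eq:def}. It is periodic if it is invariant under a full-rank lattice of translations.

Our main result is that long loops are exponentially rare at every edge weight. Write $\ell_v$ for the component of the vertex $v$ and $|\ell_v|\in[0,\infty]$ for its number of edges.

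\begin{theorem}\label{thm:main}
Fix $n>4/\sqrt3$. There is $c>0$, depending only on $n$, such that the following holds for all $x>0$. If $\P$ is a periodic Gibbs measure and $F$ is a fundamental set of vertices for its lattice of periods, then
\[
\frac1{|F|}\sum_{v\in F}\P(|\ell_v|\ge m)\le c^{-1}e^{-cm}\qquad\text{for all }m\ge1.
\]
\end{theorem}

\begin{remark}
It follows that $\P$-almost surely there is no infinite path and each face is surrounded by finitely many loops. By a union bound, the length of the longest loop around a given face has an exponential tail. The conclusion is expected for all $n>2$, and we do not prove it for $2<n\le4/\sqrt3$. The number $4/\sqrt3$ is the spectral radius of the auxiliary graph used in Section~\ref{sec:prelim}.
\end{remark}

We deduce Theorem~\ref{thm:main} from a finite-volume estimate that allows arbitrary boundary conditions. Identify the vertices of $\mathbb H$ with the triangles of the dual triangular lattice. Let $Q_R$ be a lattice rhombus of side $R$, made of $|Q_R|=2R^2$ triangles, and let $Y_m$ be the number of $v\in Q_R$ with $|\ell_v|\ge m$.

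\begin{theorem}\label{thm:finite}
Fix $n>4/\sqrt3$. There is $c>0$, depending only on $n$, such that for all $x>0$ and $m\ge1$,
\[
\limsup_{R\to\infty}\frac1{|Q_R|}\log\sup_\xi\E^\xi_{Q_R}\big[e^{cY_m}\big]\le c^{-1}e^{-cm}.
\]
\end{theorem}

\begin{remark}
Theorem~\ref{thm:finite} also produces a translation-invariant Gibbs measure. View $\P^\emptyset_{Q_R}$ from a uniformly chosen face. Any subsequential limit has no infinite path. The kernels \eqref{eq:def} are continuous at such configurations, so the limit is Gibbs.
\end{remark}

We now review earlier work and describe the proof, indicating where its ingredients come from. The lectures of Peled and Spinka \cite{PS} give a broad account of the subject.

The model was introduced in \cite{DMNS} as a graphical counterpart of the spin $O(n)$ model. For $n\le2$, Nienhuis \cite{Nie} predicted a transition to a phase with macroscopic loops at $x_c(n)=(2+\sqrt{2-n})^{-1/2}$. Macroscopic loops are known at $x_c(n)$ for $n\in[1,2]$ \cite{DGPS} and for $n=2$, $x\in[1/\sqrt2,1]$ \cite{GL}. Infinitely many loops surround each face when $n\in[1,2]$ and $x\in[1/\sqrt2,1]$ \cite{GHZ}. For $n>2$ the loops are expected to be exponentially small at every $x$, in line with Polyakov's prediction for the spin model \cite{Pol}. The closest earlier result is that of Duminil-Copin, Peled, Samotij and Spinka \cite{DPSS}. They proved this for all sufficiently large $n$, by a perturbative argument, in domains adapted to one of three ground states. For general $n>1$, exponential decay was proved for small $x$ by Taggi \cite{Tag} and for $x<1/\sqrt3+\varepsilon(n)$ by Glazman and Manolescu \cite{GM}.

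Polyakov's prediction for the spin model was recently proved by OpenAI \cite{OAI} and by Ding, Huang and Yang \cite{DHY}. The latter also treat a loop soup model with any real number $N>2$ of components. These proofs do not apply to \eqref{eq:def}. Even for integer $n$, its spin representation has weights of both signs once $x>1/n$. No correlation inequality is available at large $x$. Moreover, the model is expected to have a critical point of hard hexagon type for every $n>2$ \cite{GBW}, so one cannot hope to prove exponential mixing of all observables.

We do take our guiding idea from \cite{DHY}: single out two colours that carry a $U(1)$ symmetry, and use the remaining loop weight to confine them to a thin set. We implement it with the height representation of loop models due to Pasquier \cite{Pas}, in its dilute form \cite{WNS}. The heights live on the half-line $\{0,1,2,\dots\}$ with the edge $\{0,1\}$ doubled. Loops between heights $0$ and $1$, which we call ground loops, therefore come in two colours. Along nested loops the height performs a transient Markov chain, so few ground loops surround any given point.

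Three difficulties remain. The first is that there is no finite-size criterion for exponential decay. Instead, we allow a ground loop to change colour at \emph{vortices} of fugacity $\delta$, which play the role of the ghost field of Aizenman and Barsky \cite{ABa}. If vortices occur in pairs, their density $\rho$ satisfies $d\log\rho/d\log\delta\approx2$, and the free energy exceeds that of the loop model by at most $C\delta^2$. We show that this bound excludes long loops by placing the fugacity in a thin tube around a polygon. This step is related to the tortuosity estimates of Aizenman and Burchard \cite{ABu}.

The second difficulty is to show that vortices pair up, since no spin wave is available. We replace it by a tail bound (Theorem~\ref{thm:tail}): a current cannot have a large-scale circulation unless it has energy at every smaller scale. Transience bounds the sum of these energies over scales, so isolated vortices are rare. The tail bound is inspired by the forward and backward martingales of \cite{LZ,NPSS} and by the sliding-scale infrared bound of \cite{ADC}.

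The third difficulty is that the tail bound needs reflection positivity in three directions at once, which a torus does not provide (see \cite{Bis} for the usual torus constructions). In Section~\ref{sec:RP} we obtain such a state as a limit of hexagons whose shape is chosen by a variational principle.

\section{Preliminaries}\label{sec:prelim}

We fix $n>4/\sqrt3$ and $x>0$. The constants $c,C$ are positive, depend only on $n$, and may change from line to line. Numbered constants are fixed. The terms $O(\cdot)$ and $o(\cdot)$ refer to a growing region and may depend on all other parameters.

\subsection{A height function with vortices}

Let $\T$ be the triangular lattice dual to $\mathbb H$, with unit edges and one horizontal direction. We call its vertices \emph{sites}, and write $B(o,r)$ for a Euclidean disc. A \emph{mirror} is a straight line $\M$ made of edges of $\T$, and $\theta_\M$ is the reflection in it. These reflections generate a group $\mathcal W$ that acts transitively on triangles. The group contains the translations by three vectors $\nu_1,\nu_2,\nu_3$ of length $\sqrt3$, normal to the three families of mirrors and with sum zero. We take $\nu_1$ vertical. These vectors generate a triangular lattice $\Lambda$ with $3\T\subset\Lambda\subset\T$, and $\mathcal W$ preserves $\Lambda$.

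Define
\[
\psi_0=1,\qquad\psi_1=\tfrac n2,\qquad\psi_2=\tfrac{n^2}2-2,\qquad\psi_{k+1}=n\psi_k-\psi_{k-1}\quad(k\ge2).
\]
Write $n=q+q^{-1}$ with $q>1$, so that our assumption reads $q^2>3$. Then $\psi_2-\psi_1/q=(q^2-3)/2>0$, and $\psi_{k+1}-\psi_k/q=q(\psi_k-\psi_{k-1}/q)$ for $k\ge2$. Hence $\psi$ is positive and grows exponentially.

Fix an integer $K\ge2$, which will be sent to infinity at the very end. A \emph{configuration} consists of a function $H:\T\to\{0,\dots,K\}$ that changes by at most $1$ along each edge, together with a sign $\varepsilon_e=\pm1$ on each \emph{ground edge}, that is, each edge whose ends have heights $0$ and $1$. A triangle has no ground edge or two. It is a \emph{vortex} if it has two and their signs differ.

The weight of a triangle with fugacity $\delta\in[0,1]$ is defined as follows. It is $1$ if the three heights are equal. If two heights equal $k$ and the third equals $k'\ne k$, it is $x(\psi_{k'}/\psi_k)^{1/6}$, multiplied by $\delta$ if the triangle is a vortex. We also allow the symbol $*$ in place of a fugacity. A triangle marked $*$ has weight $1$ if its three heights vanish and weight $0$ otherwise.

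A \emph{pattern} $\bd=(\delta_v)$ assigns a fugacity to finitely many triangles and $*$ to all others. Its partition function $Z(\bd)$ is the sum over configurations of the product of the weights. For a finite set $\Omega$ of sites, $Z(\Omega)$ and $P_\Omega$ denote the partition function and the probability measure obtained by requiring $H=0$ off $\Omega$ and giving every triangle the same fugacity $\delta$.

When the fugacities are bounded below, we can cut along any finite set $\Gamma$ of sites. Replace $H$ by $\min(H,\mathrm{dist}(\cdot,\Gamma))$, with the graph distance, and give new ground edges the sign $+$. This changes the configuration only within distance $K+1$ of $\Gamma$, and it keeps the weight positive. So for any of these partition functions,
\begin{equation}\label{eq:cut}
Z(\,\cdot\,;\,H|_\Gamma=0)\le Z(\,\cdot\,)\le e^{O(|\Gamma|)}Z(\,\cdot\,;\,H|_\Gamma=0).
\end{equation}
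A partition function factorizes across a closed lattice path on which $H=0$. Cutting along a grid of rhombi therefore gives, for $\delta\in(0,1]$, a free energy $f(\delta)$ per triangle:
\begin{equation}\label{eq:pressure}
\log Z(\Omega)=2f(\delta)|\Omega|+o(R^2),
\end{equation}
uniformly over sets $\Omega$ formed by the sites in a convex set of diameter at most $R$. The function $f$ depends on $K$, and it is convex in $\log\delta$. Let $\rho(\delta)\in[0,1]$ be its right derivative with respect to $\log\delta$. We call $\delta\in(0,1)$ \emph{regular} if the monotone function $\rho$ is differentiable there. Almost every $\delta$ is regular.

\subsection{Relation to the loop model}

Put $a_{01}=a_{10}=2$, and $a_{kk'}=1$ for all other pairs $k,k'\ge0$ with $|k-k'|=1$. By the definition of $\psi$,
\[
p(k,k')=\frac{a_{kk'}\psi_{k'}}{n\psi_k}
\]
is a Markov kernel on $\{0,1,2,\dots\}$, with $p(0,1)=1$ and $p(1,0)=4/n^2$. It is the random walk with conductances $a_{kk'}\psi_k\psi_{k'}$. These grow exponentially, so \emph{$p$ is transient}.

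Given a finite loop configuration $\omega$, let $\mathbf E_\omega$ denote expectation over the following heights. The unbounded region has height $0$, and on entering each loop the height makes an independent step of $p$. A \emph{ground loop} is a loop between heights $0$ and $1$. We identify a loop with the set of triangles it visits, and put
\[
G_{\bd}(\ell)=\sum_{V\subset\ell,\ |V|\text{ even}}\ \prod_{v\in V}\delta_v
=\frac12\prod_{v\in\ell}(1+\delta_v)+\frac12\prod_{v\in\ell}(1-\delta_v).
\]
This is at least $1$ and is nondecreasing in each $\delta_v$.

\begin{lemma}\label{lem:rep}
Let $Q$ be a rhombus and let $\bd$ be a pattern with values in $[0,1]$ on $Q$ and $*$ elsewhere. Then
\begin{equation}\label{eq:rep}
Z(\bd)=Z^\emptyset_Q\ \E^\emptyset_Q\,\mathbf E_\omega\Big[\mathbf 1_{H\le K}\prod_{\ell\text{ ground}}G_{\bd}(\ell)\Big].
\end{equation}
Under any $P_\Omega$, a given triangle is a vortex with probability at most $\delta$, and two given distinct triangles are both vortices with probability at most $\delta^2$.
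\end{lemma}

\begin{proof}
The level lines of $H$ form a loop configuration. Consider a loop $\ell$ with height $k$ just outside and $k'$ just inside. It has six more convex corners than concave ones, so its triangles contribute $x^{|\ell|}\psi_{k'}/\psi_k$ apart from the fugacities. On a ground loop, each even set of vortices arises from two choices of signs, so summing over signs gives a further factor $2G_{\bd}(\ell)$. Thus $\ell$ has weight $x^{|\ell|}\,n\,p(k,k')$, multiplied by $G_{\bd}(\ell)$ if it is a ground loop. This proves \eqref{eq:rep}.

Given $H$, the vortex sets of different ground loops are independent, and each is an even subset $V$ of its loop with weight $\delta^{|V|}$. Removing two specified vortices from one loop is injective and divides the weight by $\delta^2$. For $\delta\le1$, the odd subsets of any finite set have total weight at most that of the even subsets. So a single specified vortex has conditional probability at most $\delta$. Both bounds follow.
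\end{proof}

The limit $\mathfrak f=\lim_R|Q_R|^{-1}\log Z^\emptyset_{Q_R}$ exists by supermultiplicativity. For constant $\delta$ we have $G_\delta(\ell)\le e^{\delta|\ell|}$, so \eqref{eq:rep} gives
\begin{equation}\label{eq:trivial}
f(\delta)\le\mathfrak f+\delta .
\end{equation}

\subsection{A chessboard estimate}

The next lemma is a version of the chessboard estimate of \cite{FILS} for triangular cells. Put $f(*)=0$.

\begin{lemma}\label{lem:chess}
Every pattern with positive fugacities satisfies $\log Z(\bd)\le\sum_vf(\delta_v)$.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$ and a finite set of positive fugacities. We consider only patterns that use these fugacities and are not identically $*$. Let
\[
\Phi(\bd)=\log Z(\bd)-\sum_{v:\,\delta_v\ne*}(f(\delta_v)+\epsilon),
\]
and let $\Per(\bd)$ be the number of edges of $\T$ whose two triangles have different values.

We first check that $\lambda=\sup\Phi/\Per$ is finite. Tile the plane by rhombi of side $l$, and use \eqref{eq:cut} on the boundaries of the rhombi that are not entirely marked $*$. The cost is $e^{O(l)}$ per rhombus. If $l$ is large, then by \eqref{eq:pressure} a rhombus on which $\bd$ is constant contributes at most $0$ to the resulting bound on $\Phi$. There are at most $\Per(\bd)$ other rhombi, and each contributes a bounded amount.

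Now choose a family of mirrors containing at least a third of the edges counted by $\Per(\bd)$. These mirrors cut the plane into strips. Let $\mathsf B_i$ be the transfer matrix of the $i$-th strip, indexed by the configurations on its two boundary lines. It has finitely many nonzero entries, and $Z(\bd)\le\prod_i\|\mathsf B_i\|$ with the Euclidean operator norm. Let $\bd^{(j)}$ consist of $2j$ successively reflected copies of the $i$-th strip, with $*$ elsewhere. The norm $\|\mathsf B_i\|^{2j}$ is at most the sum of the entries of $(\mathsf B_i\mathsf B_i^{\mathsf t})^j$. Cutting along the top and bottom lines, as in \eqref{eq:cut}, bounds this sum by $Z(\bd^{(j)})$ times a factor independent of $j$. Moreover $\Per(\bd^{(j)})=2j\,\Per_i+O(1)$, where $\Per_i$ counts only the edges interior to the strip. Letting $j\to\infty$ gives
\[
\log\|\mathsf B_i\|\le\sum_{v\text{ in strip }i,\ \delta_v\ne*}(f(\delta_v)+\epsilon)+\lambda\,\Per_i .
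\]
If $\lambda>0$, summing over $i$ yields $\Phi(\bd)\le\frac23\lambda\,\Per(\bd)$ for every pattern, contradicting the definition of $\lambda$. Hence $\Phi\le0$, and we let $\epsilon\to0$.
\end{proof}

\section{Reflection positivity in three directions}\label{sec:RP}

In this section we construct the infinite-volume state used in the rest of the paper. A function is \emph{local} if it depends on finitely many heights and signs.

\begin{theorem}\label{thm:RP}
For every $K$ and $\delta\in(0,1]$ there is a weak limit $P$ of measures $P_\Omega$, with $\Omega$ exhausting $\T$, that is invariant under $\mathcal W$ and satisfies
\begin{equation}\label{eq:RP}
E[F\cdot\theta_\M F]\ge0
\end{equation}
for every mirror $\M$ and every real local $F$ that depends only on one closed side of $\M$.
\end{theorem}

\begin{proof}
\textsf{Step 1: choice of the domain.}
Let $U$ be the set of six unit vectors of $\T$. For $a\in(\frac12\mathbb Z)^U$ with $|a_u-R|\le R/10$ for all $u$, put
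\[
\Omega(a)=\{z\in\T:\langle z,u\rangle\le a_u\text{ for all }u\in U\}.
\]
Each side of this hexagon is perpendicular to a family of mirrors. Let $\Delta(a)=\log Z(\Omega(a))-2f(\delta)|\Omega(a)|$ and $\Pi(a)=\sum_u(a_u-R)^2$. By \eqref{eq:pressure} there are positive $\epsilon_R\to0$ with $|\Delta|\le\epsilon_R^2R^2$. Choose $a$ to maximize $\Delta-\epsilon_R\Pi$, and put $\Omega=\Omega(a)$. Comparison with $a\equiv R$ shows that $|a_u-R|=o(R)$.

Fix an integer $t$ and let $\M_t$ be the horizontal mirror at height $t\sqrt3/2$. The other two directions are treated in the same way. For a configuration on $\M_t$ that vanishes off $\Omega$, let $\varphi_t^+$ and $\varphi_t^-$ be the partition functions of the parts above and below $\M_t$. Then
\[
Z(\Omega)=\langle\varphi_t^+,\varphi_t^-\rangle,\qquad\|\varphi_t^\pm\|^2=Z(\Omega^\pm),
\]
where $\Omega^\pm$ is the union of one closed half of $\Omega$ with its reflection. Note that $|\Omega^+|+|\Omega^-|=2|\Omega|$.

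For large $R$ the mirror meets the two vertical sides of $\Omega$ near their midpoints, and so $\Omega^\pm=\Omega(a^\pm)$ are again admissible hexagons. Explicitly, for each of the two pairs $u=(\pm\frac12,\frac{\sqrt3}2)$, $\bar u=(\pm\frac12,-\frac{\sqrt3}2)$,
\[
a^+_{\bar u}=a_u-\tfrac32t,\qquad a^-_u=a_{\bar u}+\tfrac32t,
\]
and all other coordinates are unchanged. Hence $\frac12(\Pi(a^+)+\Pi(a^-))-\Pi(a)=\frac92t^2+bt$, where $b$ does not depend on $t$. By Cauchy--Schwarz and the maximality of $a$,
\[
0\le d(t):=\log\frac{\|\varphi_t^+\|\,\|\varphi_t^-\|}{\langle\varphi_t^+,\varphi_t^-\rangle}
=\frac{\Delta(a^+)+\Delta(a^-)}2-\Delta(a)\le\epsilon_R\big(\tfrac92t^2+bt\big).
\]
Adding the same inequality for $-t$ gives
\begin{equation}\label{eq:defect}
d(t)\le9\epsilon_Rt^2\longrightarrow0 .
\end{equation}

\textsf{Step 2: symmetry of the limit.}
Fix $w\ge1$, and identify $\M_{t+w}$ with $\M_{t-w}$ by reflection in $\M_t$. The part of $\Omega$ between these lines is symmetric about $\M_t$. So its transfer matrix is $\mathsf T=\mathsf B^{\mathsf t}\mathsf B$, where $\mathsf B$ is the transfer matrix from $\M_{t+w}$ to $\M_t$. In particular $\mathsf T$ is positive semidefinite. Put $\alpha=\varphi^+_{t+w}$ and $\beta=\varphi^-_{t-w}$, so that $\varphi^+_{t-w}=\mathsf T\alpha$ and $\varphi^-_{t+w}=\mathsf T\beta$. By \eqref{eq:defect} at $t+w$ and $t-w$,
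\[
\langle\alpha,\mathsf T\beta\rangle\sim\|\alpha\|\,\|\mathsf T\beta\|\sim\|\mathsf T\alpha\|\,\|\beta\|\qquad(R\to\infty).
\]
On the other hand,
\[
\langle\alpha,\mathsf T\beta\rangle^2\le\langle\alpha,\mathsf T\alpha\rangle\langle\beta,\mathsf T\beta\rangle\le\langle\alpha,\mathsf T\alpha\rangle\,\|\beta\|\,\|\mathsf T\beta\|.
\]
Therefore $\langle\alpha,\mathsf T\alpha\rangle\sim\|\alpha\|\,\|\mathsf T\alpha\|$. After normalization, the three vectors $\alpha$, $\beta$ and $\mathsf T\alpha$ are thus within $o(1)$ of each other in $\ell^2$.

Under $P_\Omega$, the law on $\M_{t-w}$ is proportional to the pointwise product $\beta\cdot\mathsf T\alpha$. It is within $o(1)$ in total variation of the law proportional to $\alpha\cdot\mathsf T\alpha$. So the law of the whole strip is within $o(1)$ of the law with boundary weight $\alpha$ at both ends. Under the latter, the upper half and the reflected lower half are independent and identically distributed given the configuration on $\M_t$. This law is therefore invariant under $\theta_{\M_t}$ and satisfies \eqref{eq:RP}. Since $t$, $w$ and the direction were arbitrary, any subsequential limit of $P_\Omega$ has the required properties.
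\end{proof}

From now on $P$ denotes such a state and $E$ its expectation. Let $N_Q$ be the number of vortices in $Q$. The proof of the next corollary follows an argument of Biskup and Koteck\'y \cite{BK}.

\begin{corollary}\label{cor:mgf}
Let $Q$ be a rhombus whose side is a multiple of $3$. For all $\delta'\in(0,1]$,
\begin{equation}\label{eq:mgf}
\log E\big[(\delta'/\delta)^{N_Q}\big]\le|Q|\,\big(f(\delta')-f(\delta)\big).
\end{equation}
If $\delta$ is regular, each triangle is a vortex with probability $\rho(\delta)$, and
\begin{equation}\label{eq:var}
\mathrm{Var}(N_Q)\le|Q|\,\frac{d\rho}{d\log\delta}.
\end{equation}
\end{corollary}

\begin{proof}
Let $Q^1,\dots,Q^{j^2}$ be translates of $Q$ tiling a rhombus $Q'$, and put
\[
X_i=(\delta'/\delta)^{N_{Q^i}}e^{-|Q|(f(\delta')-f(\delta))}.
\]
For a set $I$ of indices, let $\bd_I$ equal $\delta'$ on $\bigcup_{i\in I}Q^i$, equal $\delta$ on the rest of $Q'$, and equal $*$ elsewhere. Cutting along $\partial Q'$ shows, uniformly in large $\Omega$, that the $P_\Omega$-expectation of $\prod_{i\in I}(\delta'/\delta)^{N_{Q^i}}$ is at most $e^{O(j)}Z(\bd_I)/Z(\bd_\emptyset)$. By Lemma~\ref{lem:chess} and \eqref{eq:pressure}, $E\prod_{i\in I}X_i\le e^{o(j^2)}$ uniformly in $I$. Hence $E\prod_i(1-t+tX_i)\le e^{o(j^2)}$ for $t\in(0,1)$. The $X_i$ are identically distributed, so Jensen's inequality gives $E\log(1-t+tX_1)\le0$. Letting $t\to0$ gives $EX_1\le1$, which is \eqref{eq:mgf}.

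At a regular $\delta$, expand both sides of \eqref{eq:mgf} to second order in $\log(\delta'/\delta)$. The first-order terms give $EN_Q=|Q|\rho$, and the second-order terms give \eqref{eq:var}. Finally, $\mathcal W$ acts transitively on triangles.
\end{proof}

\section{A tail bound for the current}\label{sec:tail}

In this section we show that a large-scale fluctuation of the current of ground loops requires energy at small scales. Only Theorem~\ref{thm:RP} is used, and all constants are absolute.

A \emph{form} is an antisymmetric function on oriented edges. Define a form on $\T$ by $\eta(z,z')=\varepsilon_{zz'}(H(z')-H(z))$ on ground edges and $\eta=0$ on other edges. Its circulation around a triangle is $\pm2$ at a vortex and $0$ otherwise.

Each edge $e$ of $\Lambda$ is the long diagonal of a pair of adjacent triangles of $\T$. Let $\zeta(e)$ be the average of the sums of $\eta$ along the two paths of length two joining its ends. For an integer $s\ge0$, let $\kappa_s$ be the law of $k_1\nu_1+k_2\nu_2+k_3\nu_3$, where the $k_i$ are independent and uniform in $\{-s,\dots,s\}$. Define the current at scale $s$ by
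\[
\zeta_s(e)=\sum_{y\in\Lambda}\kappa_s(y)\,\zeta(e+y).
\]
Thus $\zeta_0=\zeta$ and $|\zeta_s|\le2$. The variable $\zeta_s(e)$ depends only on the configuration within distance $6s+1$ of $e$, and $\theta_\M(\zeta_s(e))=\zeta_s(\theta_\M e)$ for every mirror.

For a finitely supported deterministic form $A$ on $\Lambda$, put
\[
\langle A,\zeta_s\rangle=\sum_eA(e)\zeta_s(e),\qquad
W_s(A)=(s+1)^2\sum_eA(e)^2\sum_{e'\sim e}\zeta_s(e')^2 .
\]
Each edge is counted once, and $e'\sim e$ means that $e$ and $e'$ are sides, possibly equal, of a triangle of $\Lambda$.

\begin{theorem}\label{thm:tail}
For all $s$, $A$ and $u,b>0$,
\[
P\big(|\langle A,\zeta_s\rangle|\ge u\sqrt b,\ W_s(A)\le b\big)\le C\exp(-cu^{2/3}).
\]
\end{theorem}

We obtain this by applying the following lemma in each of the three directions.

\begin{lemma}\label{lem:odd}
Let $w\ge1$. For each $\M$ in a finite set of parallel mirrors, let $D_\M$ be a real local function that depends only on the configuration within distance $w$ of $\M$ and satisfies $\theta_\M D_\M=-D_\M$. Then for all $u,b>0$,
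\[
P\Big(\Big|\sum_\M D_\M\Big|\ge u,\ w\sum_\M D_\M^2\le b\Big)\le2e^{-cu^2/b}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:tail} assuming Lemma~\ref{lem:odd}]
After rescaling $A$ and splitting it by direction, we may assume that $b=1$ and that $A$ is supported on vertical edges. Put $w=s+1$ and $W=W_s(A)$. All variables below depend on the configuration within distance $10w$ of their mirror, and the factor $10$ only affects constants.

Each vertical edge $e$ is bisected by a horizontal mirror $\M(e)$, and $\theta_{\M(e)}$ reverses $e$. So $X_\M=\sum_{e:\,\M(e)=\M}A(e)\zeta_s(e)$ is odd under $\theta_\M$, and Lemma~\ref{lem:odd} gives
\[
P\Big(|\langle A,\zeta_s\rangle|\ge u,\ w\sum_\M X_\M^2\le u^{4/3}\Big)\le2e^{-cu^{2/3}}.
\]
It remains to bound the probability of $\mathcal E=\{w\sum_\M X_\M^2>u^{4/3},\ W\le1\}$. Take independent fair signs $\sigma_\M$ and put $\widetilde X=\sqrt w\sum_\M\sigma_\M X_\M$. By the Paley--Zygmund inequality for the signs,
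\begin{equation}\label{eq:PZ}
P(\mathcal E)\le12\,P\big(|\widetilde X|\ge\tfrac12u^{2/3},\ W\le1\big).
\end{equation}

Let $e,e_2,e_3$ be the cyclically oriented sides of the triangle of $\Lambda$ to the right of $e$, with $e_i$ parallel to $\nu_i$. Let $\N_i(e)$ be the mirror bisecting $e_i$. Reflection in $\N_2(e)$ exchanges $e$ and $e_3$ and reverses the cyclic orientation. So in
\[
\zeta_s(e)=\big[\zeta_s(e)+\zeta_s(e_3)\big]-\zeta_s(e_3),
\]
the first term is odd under $\theta_{\N_2(e)}$ and the second is odd under $\theta_{\N_3(e)}$. Substituting this in $\widetilde X$ writes it as a sum of two expressions of the form $\sum_\N D_\N$. In each of them $\N$ runs over one oblique family of mirrors, and $D_\N$ is odd under $\theta_\N$ for fixed signs.

Consider one of these two expressions. The mirrors $\M(e)$ and $\N_i(e)$ meet at the centre of the chosen triangle, so together they determine $e$. Thus the terms of a given $D_\N$ carry distinct signs $\sigma_\M$. Given the configuration, $D_\N$ is a Rademacher sum with some variance $V_\N$, and $w\sum_\N V_\N\le2W$. Such a sum satisfies $E_\sigma\exp(D_\N^2/(4V_\N))\le2$. By convexity, $E_\sigma\exp\big(\sum_\N D_\N^2/(4\sum_\N V_\N)\big)\le2$ as well. Hence
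\[
P\Big(w\sum_\N D_\N^2>u^{2/3},\ W\le1\Big)\le2e^{-u^{2/3}/8}.
\]
For fixed signs, Lemma~\ref{lem:odd} gives
\[
P\Big(\Big|\sum_\N D_\N\Big|\ge\tfrac14u^{2/3},\ w\sum_\N D_\N^2\le u^{2/3}\Big)\le2e^{-cu^{2/3}}.
\]
Inserting the last two bounds in \eqref{eq:PZ} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:odd}]
Number the parallel mirrors $\M_t$, $t\in\mathbb Z$. After enlarging $w$ by a bounded factor, we may assume that $w$ is an integer and that $D_{\M_t}$ depends only on the closed strip between $\M_{t-w}$ and $\M_{t+w}$.

\textsf{Step 1: transfer operators.}
We use the Osterwalder--Schrader construction. On complex local functions of the closed half-plane above $\M_0$, the form $\langle F,F'\rangle=E[\overline{\theta_{\M_0}F}\,F']$ is positive semidefinite. Let $\mathcal H$ be the associated Hilbert space, and let $\tau=\theta_{\M_w}\theta_{\M_0}$ be the translation taking $\M_0$ to $\M_{2w}$. For a local function $g$ of the strip between these two mirrors, put $\widehat gF=g\cdot\tau F$. Invariance under $\theta_{\M_w}$ shows that the adjoint of $\widehat g$ is the operator associated with $\overline{\theta_{\M_w}g}$. Repeated use of Cauchy--Schwarz gives
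\[
\|\widehat gF\|^2\le\|F\|^{2-2^{1-k}}\big\langle F,(\widehat g^{\,*}\widehat g)^{2^k}F\big\rangle^{2^{-k}}
\le\|F\|^{2-2^{1-k}}\,\|g\|_\infty^2\,\|F\|_\infty^{2^{1-k}} .
\]
Letting $k\to\infty$, we get $\|\widehat g\|\le\|g\|_\infty$. The operator $\mathsf T=\widehat1$ is nonnegative, by \eqref{eq:RP} for $\M_w$.

Let $D$ be a real function of the strip that is odd under $\theta_{\M_w}$. We claim that
\begin{equation}\label{eq:contract}
\big\|\widehat{\phi(D)}\big\|\le1,\qquad\text{where }\phi(y)=\tfrac12(1+\cos y)+\tfrac13\sin y .
\end{equation}
The operators $\mathsf C=\widehat{\cos D}$ and $\mathsf S=\widehat{\sin D}$ are real, and $\mathsf S$ is antisymmetric. For real unit vectors $F,F'$, put $\alpha=1-\langle F',\mathsf TF\rangle$ and $\beta=1-\langle F',\mathsf CF\rangle$. Since $0\le\mathsf T\le1$, polarization gives $\langle F',\mathsf TF\rangle\le\frac14\|F+F'\|^2$, that is, $\|F-F'\|^2\le4\alpha$. Since $\|\mathsf C+i\mathsf S\|\le1$, we have $\|\mathsf SF\|^2\le1-\|\mathsf CF\|^2\le2\beta$. Therefore
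\[
\langle F',\mathsf SF\rangle=\langle F'-F,\mathsf SF\rangle\le\sqrt{8\alpha\beta}\le\sqrt2\,(\alpha+\beta).
\]
It follows that $\langle F',\widehat{\phi(D)}F\rangle\le1-(\frac12-\frac{\sqrt2}3)(\alpha+\beta)\le1$, which proves \eqref{eq:contract}.

\textsf{Step 2: an exponential moment.}
There is an absolute constant $C_*\ge1$ such that $\phi(y\mathbf 1_{|y|\le1})\ge\exp(y/3-C_*y^2)$ for all real $y$. Let $t$ run over one residue class modulo $2w$. The corresponding strips are adjacent, so the expectation of a product of functions of these strips equals $\langle1,\widehat g_1\cdots\widehat g_k1\rangle$. We apply \eqref{eq:contract} to the truncations of $\lambda D_{\M_t}$, which are still odd, and obtain
\[
E\exp\Big(\sum_t\big[\tfrac\lambda3D_{\M_t}-C_*\lambda^2D_{\M_t}^2\big]\Big)\le1\qquad(\lambda\in\mathbb R).
\]
By H\"older's inequality over the $2w$ classes, the same bound holds for the sum over all mirrors once the exponent is divided by $2w$. Markov's inequality with $\lambda=\pm uw/(6C_*b)$ gives the lemma.
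\end{proof}

\section{Pairing of vortices forced by transience}

We first derive Theorems~\ref{thm:main} and~\ref{thm:finite} from the following bound on the free energy and a deterministic lemma.

\begin{theorem}\label{thm:quad}
There is $C_0\ge1$, depending only on $n$, such that $f(\delta)\le\mathfrak f+K^{-1}+C_0\delta^2$ for all $K\ge2$ and $\delta\in[K^{-1},1]$.
\end{theorem}

\begin{lemma}\label{lem:tube}
There are $c_1,C>0$, depending only on $C_0$, with the following property. For each triangle $v$ and each $m\ge1$ there is a finite set $\mathcal T(v,m)$ of pairs $(t,g)$, where $t$ is a finitely supported $[0,1]$-valued function on triangles and $g\ge0$, such that:
\begin{enumerate}
\item every loop $\ell$ of length $m$ through $v$ satisfies $\sum_{v'\in\ell}t_{v'}\ge2g$ for some $(t,g)\in\mathcal T(v,m)$;
\item $\sum_{(t,g)\in\mathcal T(v,m)}\exp(C_0\|t\|_2^2-g)\le Ce^{-2c_1m}$.
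\end{enumerate}
\end{lemma}

Lemma~\ref{lem:tube} is proved at the end of this section.

\begin{proof}[Proof of Theorem~\ref{thm:finite} assuming Theorem~\ref{thm:quad} and Lemma~\ref{lem:tube}]
Let $Q=Q_R$ and $\bd\in[0,1]^Q$. Apply Lemma~\ref{lem:chess} and Theorem~\ref{thm:quad} to the pattern $\max(\delta_v,K^{-1})$, use \eqref{eq:rep}, and let $K\to\infty$. This gives
\begin{equation}\label{eq:gauss}
\E^\emptyset_Q\,\mathbf E_\omega\Big[\prod_{\ell\text{ ground}}G_{\bd}(\ell)\Big]\le\exp\big(C_0\|\bd\|_2^2+o(R^2)\big).
\end{equation}
The error term is $\mathfrak f|Q|-\log Z_Q^\emptyset$, which does not depend on $\bd$.

A \emph{tag} is a quadruple $\tau=(v_\tau,m_\tau,t_\tau,g_\tau)$ with $v_\tau\in Q$ and $(t_\tau,g_\tau)\in\mathcal T(v_\tau,m_\tau)$. To each possible loop in $Q$, assign once and for all a tag consisting of one of its triangles, its length, and a pair given by item 1 of Lemma~\ref{lem:tube}. Disjoint loops have distinct tags. For a finite set $\mathcal S$ of tags, let $\mathcal E_{\mathcal S}$ be the event that $\mathcal S$ is the set of tags of a family of loops of $\omega$ which contains every loop surrounding one of its members.

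On $\mathcal E_{\mathcal S}$, all loops of this family are ground loops with $\mathbf E_\omega$-probability at least $(4/n^2)^{|\mathcal S|}$. Take $\bd=\max_{\tau\in\mathcal S}t_\tau$ on $Q$. Then $\|\bd\|_2^2\le\sum_\tau\|t_\tau\|_2^2$. Since $1+y\ge e^{y/2}$ on $[0,1]$, the loop with tag $\tau$ has $G_{\bd}\ge\frac12e^{g_\tau}$. So \eqref{eq:gauss} gives
\begin{equation}\label{eq:tags}
\P^\emptyset_Q(\mathcal E_{\mathcal S})\prod_{\tau\in\mathcal S}e^{c_1m_\tau}\le e^{o(R^2)}\prod_{\tau\in\mathcal S}\pi(\tau),
\qquad\pi(\tau)=\tfrac{n^2}2\,e^{c_1m_\tau+C_0\|t_\tau\|_2^2-g_\tau}.
\end{equation}
By item 2 of Lemma~\ref{lem:tube}, the tags with a given triangle and a given length $m'$ have total weight $\pi$ at most $Ce^{-c_1m'}$.

Call a tag long if $m_\tau\ge m$, and short otherwise. Consider the family formed by the loops of length at least $m$ and all loops surrounding them. In its set of tags, each short tag $\tau'$ satisfies $|v_{\tau'}-v_\tau|\le m_{\tau'}$ for some long tag $\tau$. Hence $\E_Q^\emptyset e^{c_1Y_m}$ is at most the sum of \eqref{eq:tags} over the sets $\mathcal S$ with this property. For a given long tag, the short tags allowed by it have total weight at most $\sum_{m'}Cm'^2e^{-c_1m'}\le C$. Summing first over short tags and then over long ones,
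\[
\E^\emptyset_Q\,e^{c_1Y_m}\le e^{o(R^2)}\prod_{\tau\text{ long}}\big(1+e^C\pi(\tau)\big)\le\exp\big(C|Q|e^{-c_1m}+o(R^2)\big).
\]

Finally, let $\xi$ be any boundary condition. View loop configurations as the domain walls of $\pm1$ spins on sites. Under both $\P^\xi_Q$ and $\P^\emptyset_Q$, configurations correspond bijectively to spins on the interior sites of $Q$. For the same interior spins, the edge counts and loop counts in \eqref{eq:def}, and the values of $Y_m$, differ by $O(R)$, uniformly in $\xi$. So the last bound holds for $\E^\xi_Q$ too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the Gibbs property and Jensen's inequality, $c\,\E Y_m\le\log\sup_\xi\E^\xi_{Q_R}e^{cY_m}$. By periodicity, $\E Y_m/|Q_R|$ tends to $|F|^{-1}\sum_{v\in F}\P(|\ell_v|\ge m)$. Now apply Theorem~\ref{thm:finite}.
\end{proof}

Theorem~\ref{thm:quad} follows in turn from the rarity of isolated vortices. For the rest of the paper, put
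\[
L=\log(1/\delta),\qquad J=\lfloor L^{1/4}\rfloor,\qquad S=2^J .
\]
For $o\in\Lambda$, let $I_r(o)$ be the event that $B(o,30r)$ contains exactly one vortex and that this vortex lies in $B(o,r)$.

\begin{theorem}\label{thm:isolated}
There is $\delta_0>0$, depending only on $n$, such that $P(I_r(o))\le CL^{-8}$ for all $\delta\in[K^{-1},\delta_0]$, all integers $r\ge S$ and all $o\in\Lambda$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:quad} assuming Theorem~\ref{thm:isolated}]
Decrease $\delta_0$ if necessary. Let $\delta\in[K^{-1},\delta_0]$ be regular, with $\rho=\rho(\delta)>0$. Lemma~\ref{lem:rep} and Corollary~\ref{cor:mgf} give $\rho\le\delta$. So we can choose a rhombus $Q$ of side $l\in3\mathbb N$ with
\[
\mu:=EN_Q=\rho|Q|\in[L^{-2},2L^{-2}].
\]
Put $r=\lfloor l/L^2\rfloor$. Then $r\ge c\,\delta^{-1/2}L^{-3}\ge S$.

Suppose that $N_Q=1$. The probability that some vortex of $Q$ lies within distance $32r$ of its boundary is at most $C\mu L^{-2}$. If the vortex is farther from the boundary, then $I_r(o)$ occurs for one of $CL^4$ fixed points $o$. Hence
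\[
P(N_Q=1)\le C\mu L^{-2}+CL^{-4}\le C\mu L^{-2}.
\]
Since $N_Q^2\ge2N_Q-\mathbf 1_{N_Q=1}$, we get $\mathrm{Var}(N_Q)\ge(2-CL^{-2})\mu$. By \eqref{eq:var},
\[
\frac{d\log\rho}{d\log\delta}\ge2-\frac C{\log^2(1/\delta)} .
\]
The last term is integrable with respect to $d\log\delta$ on $(0,\delta_0]$. As $\rho$ is nondecreasing and at most $1$, integration gives $\rho(\delta)\le C\delta^2$ on $[K^{-1},1)$. A second integration gives $f(\delta)\le f(K^{-1})+C\delta^2$, and \eqref{eq:trivial} completes the proof.
\end{proof}

\subsection{A first bound on long ground loops}

The proof of Theorem~\ref{thm:isolated} needs the following weak estimate of Mermin--Wagner type. Let $\gamma_k$ be the hexagonal cycle of $\Lambda$ at graph distance $k$ from the origin, oriented counterclockwise and viewed as a form. It has $6k$ edges, inradius $3k/2$ and circumradius $\sqrt3k$. The sum $\langle\gamma_k,\zeta\rangle$ is an average of circulations of $\eta$ along closed paths of $\T$ that follow $\gamma_k$ within distance $1$.

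\begin{lemma}\label{lem:MW}
If $8\le m\le1/\delta$, then for every triangle $v$,
\[
P(v\text{ lies on a ground line of length at least }m)\le C\exp\big(-c(\log m)^{1/3}\big).
\]
Here a ground line is a level line, finite or not, between heights $0$ and $1$.
\end{lemma}

\begin{proof}
We first show that every regular $\delta\le1/2$ satisfies
\begin{equation}\label{eq:MW}
\rho(\delta)\le C\delta\exp\big(-c(\log\tfrac1\delta)^{1/3}\big).
\end{equation}
We may assume that $\delta$ is small. Let $v$ be a triangle at the origin, let $r=\lceil\delta^{-1/4}\rceil$, and put $A=\sum_{k=10}^r\gamma_k/k$. Then $\sum_eA(e)^2\le6\log r$. If $v$ is the only vortex in $B(0,3r)$, then
\[
|\langle A,\zeta\rangle|=2\sum_{k=10}^r\frac1k\ge\log r .
\]
Split $A=A_1+\dots+A_6$ according to the six sides of the hexagons. Then one of the events $\mathcal E_i=\{|\langle A_i,\zeta\rangle|\ge\frac16\log r\}$ occurs. Since $W_0(A_i)\le C\log r$ always, Theorem~\ref{thm:tail} gives $P(\mathcal E_i)\le C\exp(-c(\log r)^{1/3})$.

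Each $A_i$ is supported in a cone of angle $\pi/3$, at distance at least $15$ from its apex. So some mirror $\M$ separates $v$ from the edges on which $\mathcal E_i$ depends. By the Cauchy--Schwarz inequality for \eqref{eq:RP}, and by Lemma~\ref{lem:rep},
\[
P(v\text{ is a vortex},\ \mathcal E_i)\le P(v\text{ and }\theta_\M v\text{ are vortices})^{1/2}P(\mathcal E_i)^{1/2}\le\delta\,P(\mathcal E_i)^{1/2}.
\]
The probability that $v$ and another triangle of $B(0,3r)$ are both vortices is at most $Cr^2\delta^2\le C\delta^{3/2}$. This proves \eqref{eq:MW}.

Now let $\delta\le1/m$ and $\delta'=4/m$. Integrating \eqref{eq:MW} gives
\begin{equation}\label{eq:MW2}
f(\delta')-f(\delta)\le\frac Cm\exp\big(-c(\log m)^{1/3}\big).
\end{equation}
Let $Q$ be a large rhombus as in Corollary~\ref{cor:mgf}, and let $\bd'$ equal $\delta'$ on $Q$ and $\delta$ elsewhere. Under $P_\Omega$, the conditional expectation of $(\delta'/\delta)^{N_Q}$ given $H$ is the product of $G_{\bd'}(\ell)/G_\delta(\ell)$ over ground loops. Each factor is at least $1$. If $\ell$ has $k\ge m$ triangles in $Q$, its factor is at least
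\[
\frac12\Big(\frac{1+\delta'}{1+\delta}\Big)^k\ge\frac12e^{2k/m}\ge e^{k/m}.
\]
Let $X$ count the triangles of $Q$, at distance at least $m$ from its boundary, that lie on a ground line of length at least $m$. The product is at least $e^{X/m}$. Since $X$ is local, we may pass to the limit $P$, and Jensen's inequality gives $EX\le m\log E(\delta'/\delta)^{N_Q}$. Combine this with \eqref{eq:mgf} and \eqref{eq:MW2}, divide by $|Q|$, and let $Q$ grow.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:isolated}}

Transience enters through the next lemma. It says that the energies at the $J$ scales $2,4,\dots,S$ have a bounded sum. For $o\in\Lambda$, put
\[
U(o)=S^{-2}\sum_{j=1}^J4^j\sum_{e\subset B(o,S)}\zeta_{2^j}(e)^2 .
\]

\begin{lemma}\label{lem:energy}
If $\delta_0$ is small enough and $\delta\in[K^{-1},\delta_0]$, then $E[U(o)^{64}]\le C$.
\end{lemma}

\begin{proof}
Let $m=\lceil\delta^{-1/4}\rceil$, so that $20S\le m<K$. Let $\mathcal G_0$ be the event that $B(o,3m)$ contains no vortex. Let $\mathcal G$ be the event that, in addition, no ground line of length at least $m$ meets $B(o,12S)$. By Lemmas~\ref{lem:rep} and~\ref{lem:MW},
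\[
P(\mathcal G^c)\le Cm^2\delta+CS^2e^{-cL^{1/3}}.
\]
We always have $U(o)\le CS^2$, and $S\le e^{L^{1/4}}$. Hence $E[U(o)^{64};\mathcal G^c]\le C$.

For a site $z\in B(o,10S)$, let $T(z)$ be the number of ground loops of length less than $m$ that surround $z$. We claim that
\begin{equation}\label{eq:nest}
E[T(z)^{128};\mathcal G_0]\le C.
\end{equation}
These quantities are local, so it suffices to work under $P_\Omega$. Condition on $\mathcal G_0$, on the outermost loop $\ell$ counted by $T(z)$, on its sign, and on the configuration outside it. This imposes no constraint inside $\ell$ other than the absence of vortices. The height just inside $\ell$ is $0$ or $1$, and the bound $H\le K$ holds automatically there because $|\ell|<m<K$. Condition further on the positions of the loops inside $\ell$. By the computation in Lemma~\ref{lem:rep}, the heights along the nested loops around $z$ then follow the chain $p$. This chain is transient, so its number of steps across $\{0,1\}$ has a geometric tail that depends only on $n$. This proves \eqref{eq:nest}.

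On $\mathcal G$, every ground line meeting $B(o,12S)$ is a loop of length less than $m$ with constant sign. So in $B(o,10S)$ the forms $\eta$ and $\zeta$ are the gradients of a function $h$ with $h(o)=0$ and $|h(z)|\le T(z)+T(o)$. Restrict $h$ to $\Lambda\cap B(o,10S)$ and extend it by zero. For $s\le S$ and $e\subset B(o,S)$, the value $\zeta_s(e)$ is the increment of $\kappa_s*h$ along $e$.

A character of $\Lambda$ takes values $e^{ip_1},e^{ip_2},e^{ip_3}$ on $\nu_1,\nu_2,\nu_3$, with $p_i\in[-\pi,\pi]$ and $p_1+p_2+p_3\in2\pi\mathbb Z$. Put $|p|=\max_i|p_i|$. At least two of the $|p_i|$ are at least $|p|/2$. Therefore $|\widehat\kappa_s(p)|\le\min(1,C(s|p|)^{-2})$, and $\sum_j4^j|p|^2|\widehat\kappa_{2^j}(p)|^2\le C$. By Plancherel's identity, on $\mathcal G$,
\[
U(o)\le CS^{-2}\sum_zh(z)^2\le CS^{-2}\sum_{z\in B(o,10S)}\big(T(z)+T(o)\big)^2 .
\]
The lemma follows from \eqref{eq:nest} and Minkowski's inequality.
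\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:isolated}]
By invariance we may take $o=0$. Put $A=r^{-1}\sum_{k=10r}^{11r-1}\gamma_k$. For $s\le S\le r$, the measure $\kappa_s$ is supported in $B(0,6r)$. So every translate of one of these hexagons by a point of its support lies in $B(0,26r)$ and surrounds $B(0,8r)$. On $I_r(0)$, all these translates have the same circulation $\pm2$. Thus
\begin{equation}\label{eq:flux}
|\langle A,\zeta_{2^j}\rangle|=2\qquad\text{for all }1\le j\le J\text{ on }I_r(0).
\end{equation}

Write $W^{(j)}=W_{2^j}(A)$. Since $|A|\le1/r$,
\[
\sum_{j=1}^JW^{(j)}\le Cr^{-2}\sum_{j=1}^J4^j\sum_{e\subset B(0,30r)}\zeta_{2^j}(e)^2 .
\]
Cover the edges in $B(0,30r)$ by $C(r/S)^2$ discs of radius $S$ centred in $\Lambda$. The right-hand side is at most $C$ times the average of $U$ over their centres. By Lemma~\ref{lem:energy},
\[
P\Big(\sum_jW^{(j)}>J^{1/2}\Big)\le CJ^{-32}.
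\]
Outside this event, $W^{(j)}\le J^{-1/2}$ for some $j$. By \eqref{eq:flux} and Theorem~\ref{thm:tail}, applied with $b=J^{-1/2}$ and $u=2J^{1/4}$,
\[
P(I_r(0))\le CJ^{-32}+CJ\exp(-cJ^{1/6})\le CL^{-8}.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:tube}}

We use a square function argument, in the spirit of \cite{Jon}, to find a bounded scale at which much of the loop stays close to a polygon. The fugacity is then placed on a tube around that polygon.

\begin{proof}[Proof of Lemma~\ref{lem:tube}]
Let $k\ge5$ be a large integer, to be chosen in terms of $C_0$, and put $j_*=2k^2$. If $m<2k^{j_*+1}$, take $\mathcal T(v,m)=\{(0,0)\}$. Otherwise let $m'\ge m/2$ be the largest multiple of $k^{j_*+1}$ not exceeding $m$.

Given a loop $\ell$ of length $m$ through $v$, let $\gamma:[0,m']\to\mathbb R^2$ be the piecewise linear path that starts at $v$ and visits the centres of successive triangles of $\ell$ at integer times. It is $1$-Lipschitz. Let $\gamma^{(j)}$ be the linear interpolation of $\gamma$ at the multiples of $k^j$. Its derivative $\dot\gamma^{(j)}$ is the average of $\dot\gamma$ over consecutive intervals of length $k^j$. By orthogonality of martingale differences, $\sum_j\|\dot\gamma^{(j)}-\dot\gamma^{(j+1)}\|_{L^2}^2\le m'$. So for some $1\le j\le j_*$,
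\[
\|\dot\gamma^{(j)}-\dot\gamma^{(j+1)}\|_{L^2}^2\le\frac{m'}{2k^2}.
\]
Divide $[0,m']$ into intervals $I$ of length $k^{j+1}$. The two interpolations agree at the ends of each $I$, so
\[
\sup_I|\gamma^{(j)}-\gamma^{(j+1)}|^2\le k^{j+1}\int_I|\dot\gamma^{(j)}-\dot\gamma^{(j+1)}|^2 .
\]
The right-hand side has average at most $k^{2j}/2$ over these intervals. Hence $|\gamma^{(j)}-\gamma^{(j+1)}|\le k^j$ on at least half of them. Also $|\gamma-\gamma^{(j)}|\le k^j$ everywhere. Round the vertices of $\gamma^{(j+1)}$ to the grid $k^j\mathbb Z^2$ to obtain a polygonal path $\Gamma$. Then at least $m/4$ triangles of $\ell$ have their centres within distance $3k^j$ of $\Gamma$.

Call the set of all triangles with centres within this distance the tube of $\Gamma$. The path $\Gamma$ has at most $m/k^{j+1}$ segments, each of length at most $(k+2)k^j$. So its tube has at most $C_1mk^j$ triangles, where $C_1\ge1$ is absolute. Given $v$, $m$ and $j$, there are at most $(3k)^{2m/k^{j+1}}$ possible paths $\Gamma$.

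Put $a=1/(16C_0C_1)$. Let $\mathcal T(v,m)$ consist of the pairs
\[
t=a\,k^{-j}\,\mathbf 1_{\text{tube of }\Gamma},\qquad g=\frac{am}{8k^j},
\]
over all $1\le j\le j_*$ and all possible $\Gamma$. Item 1 holds by construction. For each pair, $C_0\|t\|_2^2\le C_0C_1a^2m/k^j=g/2$. The sum in item 2 is therefore at most
\[
\sum_{j=1}^{j_*}\exp\Big(\frac m{k^j}\Big[\frac{2\log(3k)}k-\frac a{16}\Big]\Big).
\]
Choose $k$ so large that $2\log(3k)/k\le a/32$. Then item 2 holds with $c_1=a/(64k^{j_*})$.
\end{proof}

\end{document}
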